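\documentclass[12pt, reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[parfill]{parskip}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\wt}{\widetilde}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{The least period of a pseudo-Anosov map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nielsen proved in 1942 that an orientation-preserving homeomorphism of a closed orientable surface of genus $g\geq 3$ has a periodic point of period at most $2g-2$, and that this bound is optimal.
In this paper, we solve the same extremal problem for pseudo-Anosov maps: the optimal bound is exactly $g$, for every $g \geq 2$.
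For the upper bound, we use the Seiberg-Witten equations to show that each vertex of the dual Thurston norm ball of a hyperbolic surface bundle is accounted for by a multi-orbit of the suspension flow. This produces short orbits precisely in the case where the Lefschetz numbers cannot.
For the lower bound, we construct in every genus infinitely many pseudo-Anosov maps with no periodic point of period less than $g$.
\end{abstract}

\maketitle

\section{Introduction}

A homeomorphism $f$ of the closed oriented surface $\Sigma_g$ of genus $g\geq 2$ is called \emph{pseudo-Anosov} if it preserves two transverse measured singular foliations, multiplying one measure by some $\lambda>1$ and the other by $\lambda^{-1}$. The \emph{least period} of a homeomorphism $f$ is
\[P(f)=\min\{k\geq 1 \mid f^k \text{ has a fixed point}\} \ .\]
All homeomorphisms in this paper preserve orientation.

The problem of how large $P(f)$ can be goes back to Nielsen \cite{Nie42}, who showed that the maximum over all homeomorphisms of $\Sigma_g$ is $2g-2$ when $g\geq 3$. He left open the case $g=2$, where Dicks and Llibre \cite{DL96} showed that the maximum is $2$. Versions of the problem for periodic maps and non-orientable surfaces were studied by Wang \cite{Wan92}, and for surfaces with boundary by Chas \cite{Cha98} and Wu-Zhao \cite{WZ11}.

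For pseudo-Anosov maps, which form the generic case of the Nielsen-Thurston classification, we know of no general bound better than Nielsen's. We determine the optimal bound, which turns out to be about half of his.

\begin{thm} \label{thm:main}
Let $g\geq 2$.
\begin{enumerate}
    \item Every pseudo-Anosov map of $\Sigma_g$ has a periodic point of period at most $g$.
    \item There are infinitely many conjugacy classes of pseudo-Anosov maps of $\Sigma_g$ with no periodic point of period less than $g$.
\end{enumerate}
\end{thm}

The proof of (1) rests on the following principle: \emph{if the first $g$ Lefschetz numbers vanish, then the mapping torus has extra homology, and the Thurston norm on this extra homology forces a short orbit.}

\subsection{Multi-orbits and the Thurston norm}

Let $M$ be the mapping torus of a pseudo-Anosov map $f$ of $\Sigma_g$, and let $\alpha\in H^1(M;\Z)$ be the class of the fibration. A \emph{multi-orbit} is a finite formal sum of closed orbits of the suspension flow with positive integer coefficients. The \emph{period} of a multi-orbit, or of a homology class, is its pairing with $\alpha$.

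We regard the unit ball $B$ of the dual Thurston norm as a polytope in $H_1(M;\R)$. The fibration singles out a vertex $\be$ of $B$, which has period $2g-2$.

\begin{thm} \label{thm:vertices}
For every vertex $v$ of $B$, the class $\frac{1}{2}(\be-v)\in H_1(M;\R)$ is represented by a multi-orbit.
\end{thm}

The vertex $v$ need not be dual to a fibered face. Applying the theorem to two opposite vertices gives the following.

\begin{thm} \label{thm:eigenvalue}
Suppose that $1$ is an eigenvalue of the action of $f$ on $H_1(\Sigma_g;\R)$. Then there are two closed orbits, linearly independent in $H_1(M;\R)$, whose periods add up to at most $2g-2$. In particular $P(f)\leq g-1$.
\end{thm}

When $1$ is not an eigenvalue and $g \geq 3$, the bound $P(f)\leq g$ follows from a short computation with Lefschetz numbers. See Section \ref{sec:upper}.

\subsection{Spiral curves}

We sketch the construction behind Theorem \ref{thm:main}(2), which occupies Section \ref{sec:spiral}. We start from a reducible map $f_0$ that cyclically permutes a ring of $g-1$ twice-holed tori and returns to each of them by a quarter turn. This map attains Nielsen's bound. We then find a curve $c$ that runs once around the ring, is disjoint from its first $g-1$ images under $f_0$, and has an $f_0$-orbit that fills the surface. The disjointness ensures that twisting along $c$ creates no orbit of period less than $g$. The filling property ensures that enough twisting gives a pseudo-Anosov class.

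\subsection{Applications}

Theorem \ref{thm:main} restricts the homeomorphisms that lie in the upper half of Nielsen's range.

\begin{cor} \label{cor:reducible}
If a homeomorphism of $\Sigma_g$ has no periodic point of period at most $g$, then its mapping class is reducible.
\end{cor}

Fried \cite{Fri79} showed that the cone spanned by the closed orbits in $H_1(M;\R)$ is finitely generated. Theorem \ref{thm:vertices} provides short generators.

\begin{cor} \label{cor:cone}
Suppose that $b_1(M)\geq 2$. Then:
\begin{enumerate}
    \item the cone spanned by the closed orbits is spanned by those of period at most $2g-3$;
    \item the vector space $H_1(M;\R)$ is spanned by $\be$ and the closed orbits of period at most $g-1$.
\end{enumerate}
\end{cor}

In the other direction, the absence of short orbits constrains taut foliations.

\begin{cor} \label{cor:foliations}
Suppose that $f$ is pseudo-Anosov and $P(f)=g$. Then $b_1(M)=1$, and the real Euler class of every smooth cooriented taut foliation of $M$ is Poincar\'e dual to $\pm\be$.
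\end{cor}

\subsection{Relation with earlier work}

Our proof of Theorem \ref{thm:vertices} combines two known pieces of gauge theory. One is the passage from taut foliations to solutions of the Seiberg-Witten equations, due to Kronheimer and Mrowka \cite{KM97, KM04}. The other is the passage from solutions to periodic orbits, due to Lee and Taubes \cite{LT12}. Liu \cite{Liu24} used such a combination in period one to obstruct Euler classes of fillable contact structures. Floer homology is also related to fixed points of monodromies in the work of Ni \cite{Ni22} and Ghiggini-Spano \cite{GS22}.

Bounding the least period by Lefschetz numbers is Nielsen's method. Composing a rotation-like map with Dehn twists is an idea familiar from Penner's examples \cite{Pen91}. Our construction adds the choice of the curve $c$.

{\bf Notational conventions.} We write $f_*$ for the map induced on $H_1(\Sigma_g;\Z)$, $L(f)$ for the Lefschetz number, $\tau_c$ for the Dehn twist along $c$, and $i(\cdot,\cdot)$ for geometric intersection number. If $\xi$ is an oriented plane field or foliation on $M$, then $e(\xi)\in H_1(M;\R)$ denotes the Poincar\'e dual of its Euler class.

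\section{Background material and review of previous work}

This section collects the published results that we use.

\subsection{Pseudo-Anosov maps}

The fixed points of a pseudo-Anosov map of a closed surface have nonzero index and lie in distinct Nielsen classes \cite{BK82, JG93}. Applying this to the iterates gives the following.

\begin{thm} \label{thm:persist}
If $f$ is pseudo-Anosov and $f'$ is a homeomorphism isotopic to $f$, then $P(f')\leq P(f)$.
\end{thm}

A family of curves \emph{fills} $\Sigma_g$ if every essential simple closed curve has positive geometric intersection number with some member of the family.

\begin{thm}[Fathi {\cite[Section 5]{Fat87}}] \label{thm:fathi}
Let $f_0$ be a homeomorphism of $\Sigma_g$, and let $c$ be an essential simple closed curve whose $f_0$-orbit fills $\Sigma_g$. Then $\tau_c^N f_0$ is isotopic to a pseudo-Anosov map for all but finitely many $N\in\Z$.
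\end{thm}

\begin{thm}[Gerber-Katok \cite{GK82}] \label{thm:smooth}
Every pseudo-Anosov map is conjugate, by a homeomorphism isotopic to the identity, to a $C^\infty$ diffeomorphism that preserves a smooth area form.
\end{thm}

\subsection{The Thurston norm}

Let $M$ be the mapping torus of a pseudo-Anosov map $f$. We have $H_1(M;\Z)\cong \Z\oplus\operatorname{coker}(I-f_*)$, so
\begin{equation} \label{eq:betti}
b_1(M)\geq 2 \quad \Longleftrightarrow \quad \det(I-f_*)=0 \ .
\end{equation}
Since $M$ is irreducible and atoroidal, the Thurston norm $x$ is a genuine norm on $H^1(M;\R)$. Its dual unit ball $B\subset H_1(M;\R)$ is a full-dimensional polytope with $B=-B$ \cite{Thu86}. Let $V$ be the plane field tangent to the fibers, and set $\be=-e(V)$.

\begin{thm}[Thurston \cite{Thu86}, Fried \cite{Fri79}] \label{thm:face}
The maximum of $\alpha$ on $B$ is $2g-2$, and it is attained only at $\be$. In particular $\be$ is a vertex of $B$. The closed cone spanned by the closed orbits is dual to the cone
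\[\mathcal{K}=\{\beta\in H^1(M;\R)\mid x(\beta)=\langle \beta,\be\rangle\} \ .\]
\end{thm}

\begin{thm}[Gabai {\cite[Theorem 5.5]{Gab83}}, see also \cite{GY20}] \label{thm:gabai}
Every vertex of $B$ equals $e(\F)$ for some smooth cooriented taut foliation $\F$ of $M$.
\end{thm}

In general Gabai's foliations may fail to be smooth along torus components of a norm-minimizing surface. No such components are needed here, because $M$ is atoroidal.

\subsection{Taut foliations and symplectic 4-manifolds}

\begin{thm}[Eliashberg-Thurston, Eliashberg, Kronheimer-Mrowka] \label{thm:embed}
Let $\F$ be a smooth cooriented taut foliation of $M$. Then $M$ embeds as a separating hypersurface in a closed symplectic $4$-manifold $X$ such that:
\begin{enumerate}
    \item $b^+(X)\geq 2$,
    \item $c_1(X)$ restricts to the Euler class of $\F$, and
    \item the restriction map $H^2(X;\R)\to H^2(M;\R)$ is onto.
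\end{enumerate}
\end{thm}

This is the construction used in \cite{KM04}. Since (3) is important for us, we recall why it holds. By \cite{ET98}, the product $M\times[-1,1]$ has a symplectic form with weakly convex boundary whose first Chern class is the Euler class of $\F$. By \cite{Eli04}, each boundary component can be capped off by a $2$-handle followed by a Lefschetz fibration over a disc. Adding vanishing cycles, one arranges that both sides $X_1, X_2$ of $M$ have $b^+>0$ and $b_1=0$. Then $H^3(X_i,M;\R)\cong H_1(X_i;\R)=0$, so every class in $H^2(M;\R)$ extends over both sides, and hence over $X$.

By Taubes \cite{Tau94}, the canonical $\text{spin}^c$-structure of $X$ has Seiberg-Witten invariant $\pm1$.

\subsection{The Seiberg-Witten equations on a mapping torus}

Let $Y$ be a closed oriented Riemannian $3$-manifold, $\s$ a $\text{spin}^c$-structure, and $\eta$ a closed real $2$-form. The \emph{$(\s,\eta)$-equations}, for a connection $A$ on the determinant line bundle and a spinor $\Psi$, are
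\[\rho(F_A-i\eta)=(\Psi\Psi^*)_0 \ , \qquad D_A\Psi=0 \ .\]
Here $\rho$ is Clifford multiplication, and $\eta$ need not be exact. Up to rescaling $\Psi$ and $\eta$, these are the equations of \cite[Section 29]{KM07}.

Now let $Y$ be the mapping torus of a diffeomorphism $\phi$ of $\Sigma_g$ that preserves an area form. The area form induces a closed $2$-form $\omega_\phi$ on $Y$. The plane field $V$ tangent to the fibers determines a $\text{spin}^c$-structure $\s_V$. Every $\text{spin}^c$-structure has the form $\s_\Gamma=\s_V+PD(\Gamma)$ for a unique $\Gamma\in H_1(Y;\Z)$, and
\begin{equation} \label{eq:chern}
PD(c_1(\s_\Gamma))=e(V)+2\Gamma \quad \text{in } H_1(Y;\R) \ .
\end{equation}

We call $\phi$ \emph{nondegenerate} if $1$ is not an eigenvalue of $d\phi^k$ at any fixed point of any iterate $\phi^k$. Nondegenerate maps are $C^\infty$-dense among area-preserving diffeomorphisms \cite{Rob70}.

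\begin{thm}[Lee-Taubes \cite{LT12}] \label{thm:leetaubes}
Suppose that $\phi$ is nondegenerate and that $\Gamma\in H_1(Y;\Z)$ has positive period. There are a metric on $Y$ and a closed $2$-form $\eta_0$ with the following property. If $r$ is sufficiently large and the $(\s_\Gamma, r\omega_\phi+\eta_0)$-equations have a solution, then $\Gamma$ is represented by a multi-orbit of $\phi$.
\end{thm}

This is one direction of their bijection between solutions and generators of the periodic Floer chain complex. It concerns only the generators, and does not require $\Gamma$ to be monotone. See Sections 3 and 6 of \cite{LT12}.

\section{Euler classes and multi-orbits} \label{sec:euler}

In this section, $f$ is a pseudo-Anosov map of $\Sigma_g$ and $M$ is its mapping torus. Our goal is to prove Theorem \ref{thm:vertices}.

\subsection{Solutions for every closed perturbation}

We have no control over the cohomology class of $\omega_\phi$, so we need solutions for all closed forms $\eta$. We obtain them by the neck-stretching argument of \cite{KM94}.

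\begin{lemma} \label{lemma:solutions}
Let $\F$ be a smooth cooriented taut foliation of $M$. There is a $\text{spin}^c$-structure $\s$ with $PD(c_1(\s))=e(\F)$ such that the $(\s,\eta)$-equations have a solution for every metric and every closed $2$-form $\eta$.
\end{lemma}
\begin{proof}
Take $X$ as in Theorem \ref{thm:embed}. Let $\mathfrak{t}$ be its canonical $\text{spin}^c$-structure, and set $\s=\mathfrak{t}|_M$.

Fix a metric on $M$ and a closed form $\eta$. Choose a metric on $X$ that is a product on a collar of $M$. By Theorem \ref{thm:embed}(3), there is a closed form $\wt{\eta}$ on $X$ that equals the pull-back of $\eta$ on this collar. For a positive integer $T$, let $X_T$ be obtained by inserting a cylinder $[0,T]\times M$ along $M$. The form $\wt{\eta}$ extends over the cylinder by pull-back. Since $b^+(X)\geq 2$ and the invariant of $\mathfrak{t}$ is nonzero, the $4$-dimensional equations on $X_T$ perturbed by $\wt{\eta}^{\,+}$ have a solution for every $T$.

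We use the perturbed energy identity \cite[Sections 4.5 and 29.1]{KM07}. On each piece of $X_T$ bounded by slices of the cylinder, the topological energy of a solution equals its analytic energy. These energies have the following properties.
\begin{itemize}
    \item The topological energy is additive. Since $\wt{\eta}$ is closed, its value on the whole of $X_T$ depends only on $c_1(\mathfrak{t})$ and $[\wt{\eta}]$.
    \item On a subcylinder, the topological energy is twice the drop of the perturbed Chern-Simons-Dirac functional. This drop is nonnegative, because the solution is a downward gradient trajectory there.
    \item The integrand of the analytic energy is a sum of squares plus a quartic polynomial in the spinor $\Phi$. The leading term of this polynomial is a positive multiple of $|\Phi|^4$, and its other coefficients depend only on the metric and $\wt{\eta}$.
\end{itemize}
By the third property, the energy outside the cylinder is bounded below independently of $T$. By the first, the energy on the cylinder is therefore at most a constant $C$ independent of $T$. By the second, some subcylinder of length one has energy between $0$ and $C/T$.

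The compactness theorem for solutions of bounded energy \cite[Theorem 5.1.1 and Section 29]{KM07} now applies to these subcylinders. After gauge transformations, a subsequence converges on a shorter cylinder to a solution of zero energy. Such a solution is a constant trajectory, that is, a solution of the $(\s,\eta)$-equations on $M$.
\end{proof}

\subsection{From solutions to orbits}

\begin{prop} \label{prop:foliation}
Let $\F$ be a smooth cooriented taut foliation of $M$. If the class $\frac{1}{2}(\be+e(\F))$ has positive period, then it is represented by a multi-orbit of $f$.
\end{prop}
\begin{proof}
Let $\s=\s_\Gamma$ be given by Lemma \ref{lemma:solutions}. By \eqref{eq:chern}, the image of $\Gamma$ in $H_1(M;\R)$ is $\frac{1}{2}(\be+e(\F))$. Let $d>0$ be its period.

By Theorem \ref{thm:smooth}, we may assume that $f$ is a smooth area-preserving diffeomorphism. Choose nondegenerate area-preserving diffeomorphisms $\phi_n$ converging to $f$, and identify their mapping tori with $M$ by means of isotopies whose size tends to zero. By Lemma \ref{lemma:solutions} and Theorem \ref{thm:leetaubes}, the class $\Gamma$ is represented by a multi-orbit $\sum_j m_{n,j}\gamma_{n,j}$ of $\phi_n$.

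Each of these multi-orbits has period $d$. Passing to a subsequence, we may assume that the number of terms, the multiplicities $m_{n,j}=m_j$, and the periods $k_j$ of the $\gamma_{n,j}$ do not depend on $n$. We may also assume that chosen periodic points $x_{n,j}\in \Sigma_g$ on the $\gamma_{n,j}$ converge to points $x_j$.

Then $f^{k_j}(x_j)=x_j$. Let $\gamma_j$ be the loop obtained by flowing from $x_j$ for time $k_j$. It is a positive multiple of a closed orbit of $f$. For large $n$, the loop $\gamma_{n,j}$ is uniformly close to $\gamma_j$, hence homotopic to it. Thus $\Gamma=\sum_j m_j[\gamma_j]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vertices}]
If $v=\be$, we take the empty multi-orbit. Otherwise $\frac{1}{2}(\be-v)$ has positive period by Theorem \ref{thm:face}. Since $-v$ is also a vertex, Theorem \ref{thm:gabai} gives a smooth cooriented taut foliation with $e(\F)=-v$. Now apply Proposition \ref{prop:foliation}.
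\end{proof}

\section{The upper bound} \label{sec:upper}

We treat separately the two alternatives in \eqref{eq:betti}.

\subsection{Maps that fix a homology class}

For a vertex $v$ of $B$ we write $\Gamma_v=\frac{1}{2}(\be-v)$, so that
\begin{equation} \label{eq:opposite}
\Gamma_v+\Gamma_{-v}=\be \ , \qquad \Gamma_{-v}-\Gamma_v=v \ .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:eigenvalue}]
By \eqref{eq:betti}, the polytope $B$ has dimension at least two. Hence it has a vertex $v$ that is not a multiple of $\be$. By \eqref{eq:opposite}, the classes $\Gamma_v$ and $\Gamma_{-v}$ are linearly independent, and their periods add up to $2g-2$.

Represent these two classes by multi-orbits, using Theorem \ref{thm:vertices}. Both multi-orbits are nonempty, and every closed orbit is nonzero in $H_1(M;\R)$ because its period is positive. If every orbit of the first were proportional in homology to every orbit of the second, then $\Gamma_v$ and $\Gamma_{-v}$ would be proportional. So we can pick linearly independent orbits, one from each. Their periods add up to at most $2g-2$.
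\end{proof}

\subsection{Maps that fix no homology class}

\begin{lemma} \label{lemma:lefschetz}
Let $f$ be a homeomorphism of $\Sigma_g$ with $g\geq 3$. If $L(f^k)=0$ for $1\leq k\leq g-1$, then
\[L(f^g)=g\cdot\det(I-f_*) \ .\]
\end{lemma}
\begin{proof}
Write $p(t)=\det(I-tf_*)=\sum_{j=0}^{2g}a_jt^j$. Since $L(f^k)=2-\operatorname{tr}(f_*^k)$, we have
\[p(t)=(1-t)^2\exp\Big(\sum_{k\geq1}\frac{L(f^k)}{k}\,t^k\Big)\equiv (1-t)^2+\frac{L(f^g)}{g}\,t^g \pmod{t^{g+1}} \ .\]
As $g\geq 3$, this gives $a_0+\dots+a_{g-1}=0$ and $a_g=L(f^g)/g$. The map $f_*$ is symplectic, so $a_j=a_{2g-j}$. Therefore
\[p(1)=2(a_0+\dots+a_{g-1})+a_g=L(f^g)/g \ . \qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
For $g=2$ this is the theorem of Dicks and Llibre \cite{DL96}. Let $g\geq 3$, and suppose that $P(f)>g$. Then $L(f^k)=0$ for $1\leq k\leq g$, so $\det(I-f_*)=0$ by Lemma \ref{lemma:lefschetz}. Theorem \ref{thm:eigenvalue} then gives $P(f)\leq g-1$, which is a contradiction.
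\end{proof}

\section{Spiral curves and extremal maps} \label{sec:spiral}

In this section, we prove Theorem \ref{thm:main}(2). Fix $g\geq 2$ and set $m=g-1$.

\subsection{A model in genus two}

Let $R(x,y)=(-y,x)$ be the quarter turn of $\R^2/\Z^2$. Its fixed points are $p=(0,0)$ and $q=(\frac12,\frac12)$. Let $W$ be the complement of the open round discs of radius $\frac{1}{10}$ about $p$ and $q$. Let $\delta_0$ be the intersection of $W$ with the segment $\{(x,x)\mid 0\leq x\leq \frac12\}$, and set $\delta_k=R^k(\delta_0)$. The four arcs $\delta_0,\dots,\delta_3$ are disjoint, each of them joins the two boundary circles, and together they cut $W$ into two discs.

Parametrize the circle about $q$ by the counterclockwise angle $\theta\in\R/\Z$, and the circle about $p$ by the clockwise angle, with $\theta=0$ on $\delta_0$ in both cases. Attach an annulus
\[A=\{(\theta,s)\mid \theta\in \R/\Z,\ s\in[0,1]\}\]
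by gluing $s=0$ to the circle about $q$ and $s=1$ to the circle about $p$. The result is a closed orientable surface $\Sigma_2$ of genus two. Note that $R$ acts by $\theta\mapsto\theta+\frac14$ on $s=0$, and by $\theta\mapsto\theta+\frac34$ on $s=1$.

Choose a continuous nondecreasing function $u$ on $[0,1]$ with $u=\frac14$ on $[0,\frac12]$ and $u(1)=\frac34$. Define a homeomorphism $F$ of $\Sigma_2$ by
\[F=R \ \text{ on } W \ , \qquad F(\theta,s)=(\theta+u(s),s)\ \text{ on } A \ .\]
It has the following properties.
\begin{itemize}
    \item $F$ has no fixed point, since $R$ has none in $W$ and $u$ takes no integer value.
    \item $F^4$ is isotopic to $\tau_a^{\pm2}$, where $a=\{s=\frac34\}$. Indeed $R^4$ is the identity, and $4u$ increases from $1$ to $3$.
    \item $F$ preserves the continuous function $h:\Sigma_2\to\R/\Z$ that equals $s-\frac14$ on $A$ and $\frac34$ on $W$.
\end{itemize}

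The simple closed curve $\ell=\delta_0\cup(\{0\}\times[0,1])$ is disjoint from its image
\[F(\ell)=\delta_1\cup\{(u(s),s) \mid s \in [0,1]\} \ .\]
Choose $\epsilon<\frac18$ and an annular neighborhood $U=\ell\times[-\epsilon,\epsilon]$ of $\ell$, with transverse coordinate equal to $\theta$ on $A$, such that $U\cap F(U)=\varnothing$.

Let $x_0=(-\frac18,\frac14)\in A$, so that $F(x_0)=(\frac18,\frac14)$. We define the \emph{spiral} $\sigma$ to be the following arc from $x_0$ to $F(x_0)$.
\begin{itemize}
    \item It starts with the segment $[-\frac18,-\epsilon]\times\{\frac14\}$.
    \item It then runs $m$ times around $U$ in the direction of increasing $s$, while the transverse coordinate increases strictly from $-\epsilon$ to $\epsilon$.
    \item It ends with the segment $[\epsilon,\frac18]\times\{\frac14\}$.
\end{itemize}

\begin{lemma} \label{lemma:spiral}
The arc $\sigma$ is embedded, and $\sigma\cap F(\sigma)=\{F(x_0)\}$.
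\end{lemma}
\begin{proof}
The middle part of $\sigma$ is embedded because its transverse coordinate is strictly increasing. The two segments are disjoint, and they meet $U$ only at the endpoints of the middle part. So $\sigma$ is embedded.

We have $\sigma\subset U\cup J$, where $J=[-\frac18,\frac18]\times\{\frac14\}$. On the circle $s=\frac14$, the sets $U$, $F(U)$, and $F(J)$ occupy the intervals $[-\epsilon,\epsilon]$, $[\frac14-\epsilon,\frac14+\epsilon]$, and $[\frac18,\frac38]$ respectively. Hence $J\cap F(U)$ and $U\cap F(J)$ are empty, and $J\cap F(J)=\{F(x_0)\}$. Together with $U\cap F(U)=\varnothing$, this proves the lemma.
\end{proof}

\subsection{Construction in genus $g$}

Consider the infinite cyclic cover
\[\wt{\Sigma}=\{(x,t)\in\Sigma_2\times\R\mid h(x)=t \bmod 1\} \ .\]
It is connected, since $h$ has degree one on $\ell$. We call $t$ the \emph{height}. The homeomorphisms $T(x,t)=(x,t+1)$ and $\wt{F}(x,t)=(F(x),t)$ commute. Set $G=T^m\wt{F}$.

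Since $G$ raises the height by $m$, the quotient $S=\wt{\Sigma}/\langle G\rangle$ is a closed orientable surface with $\chi(S)=-2m$. Thus $S$ has genus $g$. Let $f_0$ be the homeomorphism of $S$ induced by $T$. Then $f_0^{-m}$ is the homeomorphism induced by $\wt{F}$.

\begin{lemma} \label{lemma:base}
The map $f_0$ has no periodic point of period at most $m$.
\end{lemma}
\begin{proof}
Suppose that $T^j(z)=G^k(z)$ with $1\leq j\leq m$. Comparing heights gives $j=m$ and $k=1$. Then $\wt{F}(z)=z$, which is impossible.
\end{proof}

Let $\wt{\sigma}$ be the lift of $\sigma$ that starts at $(x_0,0)$. It ends at $(F(x_0),m)=G(x_0,0)$, so it projects to a closed curve $c$ in $S$. The height is nondecreasing along $\wt{\sigma}$. It equals $0$ exactly on the initial segment and $m$ exactly on the final segment.

\begin{lemma} \label{lemma:disjoint}
The curve $c$ is simple, and $f_0^j(c)\cap c=\varnothing$ for $1\leq j\leq m$.
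\end{lemma}
\begin{proof}
Let $0\leq j\leq m$ and $k\in\Z$, with $(j,k)\neq(0,0)$. Suppose that $z$ is a point of $\wt{\sigma}\cap T^jG^k(\wt{\sigma})$. It suffices to show that $j=0$, $k=\pm1$, and $z$ is the common endpoint of the two arcs.

Comparing heights gives $|j+km|\leq m$. This leaves four cases.
\begin{enumerate}
    \item $k=0$. Then $z$ and $T^{-j}(z)$ are distinct points of $\wt{\sigma}$ with the same image in $\Sigma_2$. This contradicts the fact that $\sigma$ is embedded.
    \item $k=-1$. Then $z$ lies over $\sigma\cap F^{-1}(\sigma)$, which is $\{x_0\}$ by Lemma \ref{lemma:spiral}. The only point of $\wt{\sigma}$ over $x_0$ is $(x_0,0)$, and the only point of $T^jG^{-1}(\wt{\sigma})$ over $x_0$ is $(x_0,j)$. Hence $j=0$, and $z$ is the common endpoint.
    \item $(j,k)=(0,1)$. Applying $G^{-1}$ reduces this to the previous case.
    \item $(j,k)=(m,-2)$. The two arcs have heights in $[0,m]$ and $[-m,0]$, so $z$ has height $0$. At this height, the first arc has $\theta\in[-\frac18,-\epsilon]$ and the second has $\theta\in[\epsilon-\frac12,-\frac38]$. These intervals are disjoint in $\R/\Z$. \qedhere
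\end{enumerate}
\end{proof}

The circles at heights $\frac12,\frac32,\dots,m-\frac12$ are lifts of $a$. They project to disjoint curves $a_1,\dots,a_m$ in $S$. The curve $c$ crosses each $a_j$ exactly once, so $c$ and the $a_j$ are nonseparating.

\begin{lemma} \label{lemma:fill}
The $f_0$-orbit of $c$ fills $S$.
\end{lemma}
\begin{proof}
Write $c_k=f_0^{-km}(c)$. Since $\wt{F}$ preserves the height, each $c_k$ crosses each $a_j$ exactly once. Let $d$ be an essential simple closed curve.

Suppose first that $i(d,a_j)>0$ for some $j$. The map $f_0^{-4m}$ is isotopic to $(\tau_{a_1}\cdots\tau_{a_m})^{\pm2}$. The standard estimate for multitwists \cite[Proposition 3.4]{FM12} gives
\[i(d,c_{4n})\geq 2n\sum_{j} i(d,a_j)-i(d,c) \ ,\]
and the right-hand side is positive for large $n$.

Otherwise, $d$ can be isotoped into a component $Q$ of $S\setminus\bigcup_j a_j$. The component $Q$ is a copy of $\Sigma_2\setminus a$, that is, of $W$ with two collars attached, and $f_0^{-m}$ acts on it as $F$. The curve $c$ meets $Q$ in a single arc, which crosses $W$ once, parallel to one of the $\delta_k$. Hence $c_0,\dots,c_3$ meet $Q$ in arcs that are properly isotopic to $\delta_0,\dots,\delta_3$ in some order. These arcs cut $W$ into discs, so there is some $k$ such that $d$ cannot be isotoped off $c_k\cap Q$ within $Q$.

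Put $d$ in minimal position with $c_k\cap Q$ within $Q$. Suppose that $d$ and $c_k$ form a bigon in $S$. Each $a_j$ is essential, misses $d$, and crosses $c_k$ only once, so it cannot enter the bigon. The bigon therefore lies in $Q$, contradicting minimal position. By the bigon criterion, $i(d,c_k)>0$.
\end{proof}

\subsection{Twisting along the spiral}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
By Lemma \ref{lemma:disjoint}, the curve $c$ has a closed annular neighborhood $C$ with $f_0^j(C)\cap C=\varnothing$ for $1\leq j\leq m$. Take $\tau_c$ to be supported in $C$, and set $f_N=\tau_c^Nf_0$.

We claim that $f_N$ has no periodic point of period at most $m$. A periodic orbit of $f_N$ that misses $C$ is a periodic orbit of $f_0$, so Lemma \ref{lemma:base} applies to it. Suppose instead that the orbit contains a point $y\in C$, and let $j\geq 1$ be the least integer with $f_N^j(y)\in C$. Since $\tau_c$ preserves $C$ and is the identity outside $C$, we have $f_0^j(y)\in C$. Hence $j>m$. The period of $y$ is at least $j$, so the claim follows.

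By Lemma \ref{lemma:fill} and Theorem \ref{thm:fathi}, the map $f_N$ is isotopic to a pseudo-Anosov map $\psi_N$ for all large $N$. By Theorem \ref{thm:persist},
\[P(\psi_N)\geq P(f_N)\geq m+1=g \ .\]

It remains to distinguish conjugacy classes. Let $D(N)=\det(I-(f_N)_*)$. Since $(\tau_c^N)_*-I$ is $N$ times a fixed matrix of rank one, $D$ is an affine function of $N$. The curves $a_j$, cooriented by the height, represent one and the same nonzero homology class, and $f_0$ fixes this class. Thus $D(0)=0$. For large $N$ we have $D(N)\neq0$, by Theorem \ref{thm:eigenvalue}. Hence $D$ is injective, and the maps $\psi_N$ are pairwise non-conjugate.
\end{proof}

\section{Applications}

\subsection{Arbitrary homeomorphisms}

\begin{proof}[Proof of Corollary \ref{cor:reducible}]
Suppose that $P(f)>g$. Then $g\geq3$ by \cite{DL96}. By Theorems \ref{thm:main} and \ref{thm:persist}, the class of $f$ is not pseudo-Anosov. By the Nielsen-Thurston classification, it remains to consider the case where $f$ is isotopic to a map $f'$ of finite order.

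By Lemma \ref{lemma:lefschetz}, the map $f'$ fixes a nonzero class in $H_1(\Sigma_g;\R)$. Hence the quotient $\Sigma_g/\langle f'\rangle$ has positive genus. Take a nonseparating simple closed curve in the quotient that avoids the branch points. Its preimage is an invariant essential multicurve, so the class of $f$ is reducible.
\end{proof}

\subsection{The cone of homology directions}

\begin{proof}[Proof of Corollary \ref{cor:cone}]
A class $\beta$ lies in $\mathcal{K}$ if and only if $\langle\beta,\be-v\rangle\geq0$ for every vertex $v$ of $B$. By Theorem \ref{thm:face}, the closed cone spanned by the closed orbits is therefore spanned by the classes $\Gamma_v$.

We may omit the vertices $\pm\be$. Indeed $\Gamma_{\be}=0$, and $\Gamma_{-\be}=\Gamma_v+\Gamma_{-v}$ for any other vertex $v$. For $v\neq\pm\be$, both $\Gamma_v$ and $\Gamma_{-v}$ are represented by nonempty multi-orbits, and their periods add up to $2g-2$. So each has period at most $2g-3$. This proves (1).

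For each vertex $v$, one of the classes $\Gamma_{\pm v}$ has period at most $g-1$. By \eqref{eq:opposite}, the vertex $v$ lies in the span of this class and $\be$. Since the vertices span $H_1(M;\R)$, this proves (2).
\end{proof}

\subsection{Taut foliations}

\begin{proof}[Proof of Corollary \ref{cor:foliations}]
By Theorem \ref{thm:eigenvalue} and \eqref{eq:betti}, we have $b_1(M)=1$. Thus $B$ is the segment from $-\be$ to $\be$. Let $\F$ be a smooth cooriented taut foliation. Thurston's inequality \cite{Thu86} says that $e(\F)\in B$. After reversing the coorientation if necessary, we can write $e(\F)=-\kappa\be$ with $0\leq\kappa\leq1$.

If $\kappa<1$, then Proposition \ref{prop:foliation} gives a nonempty multi-orbit of period $(1-\kappa)(g-1)$. This contradicts $P(f)=g$, so $\kappa=1$.
\end{proof}

\end{document}
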